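\documentclass[leqno,10pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label=\normalfont(\roman*), ref=\roman*, leftmargin=2pc}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{conjecture}[thm]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Proj}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\up}[1]{\lceil #1\rceil}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\Supp}{Supp}
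\begin{document}
\title[The inequality $c_1^2\le 3c_2$ for Fano varieties]{The inequality $c_1^2\le 3c_2$ for Fano varieties\\ and the roots of their Hilbert polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that every Fano manifold of dimension $d\geq 2$ satisfies the Bogomolov--Miyaoka--Yau inequality $c_1^d\leq 3c_1^{d-2}c_2$, with equality only for $\Proj^2$. Nothing is assumed about the Picard number, the index or stability, and Gorenstein terminal singularities are allowed. Equivalently, the roots $z_i$ of the anticanonical Hilbert polynomial satisfy $\sum(z_i+1/2)^2\leq d(d-1)/36$. For arbitrary reflexive polytopes the constant $3$ fails, and we prove the inequality with constant $36/11$. This gives an inequality on $\delta$-vectors of the kind predicted by Heged\"us--Higashitani--Kasprzyk, and proves their conjecture on the volume of real reflexive polytopes when $d\leq 8$.
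\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
Let $X$ be a complex Fano variety of dimension $d\geq 2$ with Gorenstein canonical singularities, and set $H:=-K_X$. The \emph{anticanonical Hilbert polynomial} $L_X(m):=\chi(X,mH)$ has degree $d$ and constant term $1$. By Serre duality its roots are symmetric about $-1/2$. When $X$ is toric, $L_X$ is the Ehrhart polynomial
\[
L_P(m)=\sum_{j=0}^d\delta_j\binom{m+d-j}{d}
\]
of a reflexive polytope $P$, and every reflexive polytope arises in this way~\cite{Bat94}. The sequence $(\delta_0,\ldots,\delta_d)$ is the \emph{$\delta$-vector} of $P$.

Golyshev~\cite{Gol09} asked how close the roots $z$ of $L_X$ must be to the line $\operatorname{Re}z=-1/2$. His \emph{canonical strip hypothesis} is the condition
\begin{equation}\tag{CS}\label{eq:CS}
-1<\operatorname{Re}z<0.
\end{equation}
It can fail even for smooth $X$~\cite{BGM22}. Heged\"us--Higashitani--Kasprzyk~\cite{HHK} studied the question for reflexive polytopes. They call $P$ \emph{real} if all roots of $L_P$ are real. Using the Kreuzer--Skarke classification they found that real reflexive $4$-polytopes satisfy~\eqref{eq:CS}, and they inferred from the data that some inequality for $\delta$-vectors was missing. They also conjectured that $\vol(P)\geq 2^d$ for every real reflexive $P$.

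After the symmetry, the first constraint on the roots comes from their second moment, which is a ratio of Chern numbers. Terminal varieties are smooth in codimension two, so on a crepant terminal model of $X$ we can define
\[
q(X):=\frac{(c_1^2-2c_2)\cdot c_1^{d-2}}{c_1^d}.
\]

\begin{lemma}\label{lem:moment}
The roots $z_1,\ldots,z_d$ of $L_X$ satisfy
\[
\sum_{i=1}^d\Big(z_i+\frac12\Big)^2=\frac{d(d-1)}{12}\,q(X).
\]
If $L_X=L_P$ then the variance $V_P:=\sum_j\delta_j(j-d/2)^2/\sum_j\delta_j$ equals $(d+1-q(X))/12$.
\end{lemma}

\begin{proof}
Apply Hirzebruch--Riemann--Roch on a resolution that is an isomorphism over the smooth locus of the terminal model. The exceptional divisors do not contribute to the three leading coefficients, so
\[
L_X\Big(w-\frac12\Big)=\frac{H^d}{d!}\Big(w^d-\frac{d(d-1)}{24}\,q(X)\,w^{d-2}+\cdots\Big).
\]
This gives the first claim. Expanding the binomial coefficients in $L_P$ shows that the coefficient of $w^{d-2}$ inside the bracket is also $\binom d2V_P-d(d^2-1)/24$.
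\end{proof}

\noindent
Bounding the second moment from above therefore amounts to proving an inequality
\begin{equation}\tag{KM}\label{eq:KM}
c_1(X)^d\leq b\cdot c_1(X)^{d-2}c_2(X).
\end{equation}

Such \emph{Kawamata--Miyaoka inequalities} go back to~\cite{Miy87,Kaw92}, and are a basic tool in the classification of Fano varieties. For K\"ahler--Einstein manifolds one can take $b=2(d+1)/d$. That value fails in general from $d=4$ onwards, and Hisamoto--Iwai~\cite{HI26} bound the failure in terms of the delta invariant. Iwai--Jiang--Liu~\cite{IJL} showed that some $b=b(d)$ works for all terminal weak Fano varieties. They gave an explicit value for threefolds and conjectured that it could be lowered to $3$. For Picard number one, Liu--Liu obtained $b=4$ in every dimension~\cite{LL1} and $b=3$ for $\Q$-factorial terminal threefolds~\cite{LL2}. H.~Liu obtained $b=4$ for arbitrary Picard number when the $\Q$-Fano index is at least three~\cite{Liu25}, and has since proved inequalities of this type for varieties with nef anticanonical divisor~\cite{Liu26}.

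In \S\S\ref{sec:slopes}--\ref{sec:proof} we determine the best constant valid for Fano manifolds of all dimensions. It is the same as for surfaces of general type.

\begin{thm}\label{thm:main}
Let $X$ be a Fano variety of dimension $d\geq 2$ with at worst Gorenstein terminal singularities. Then
\[
c_1(X)^d\leq 3\,c_1(X)^{d-2}c_2(X),
\]
or equivalently $\sum_i(z_i+1/2)^2\leq d(d-1)/36$. Equality holds if and only if $X\cong\Proj^2$.
\end{thm}

\noindent
To our knowledge this is new for $d\geq4$, already when $X$ is smooth. The examples in \S\ref{sec:examples} show that it becomes false if ``Gorenstein'' is dropped, if ``terminal'' is weakened to ``canonical'', or if $-K_X$ is only nef and big. In particular it is not a special case of any inequality of the form~\eqref{eq:KM} for those larger classes.

General reflexive polytopes correspond to canonical singularities, so they need a larger constant. In \S\ref{sec:reflexive} we give a short toric proof of the following.

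\begin{thm}\label{thm:reflexive}
Let $P$ be a reflexive polytope of dimension $d\geq 2$. Then~\eqref{eq:KM} holds with $b=36/11$. Equivalently,
\[
V_P\geq\frac d{12}+\frac{11}{216}.
\]
When $d=4$ this reads $83\delta_2\leq 266\delta_1+1562$, and when $d=5$ it reads $47\delta_2\leq385\delta_1+1249$.
\end{thm}

\noindent
Douai~\cite{Dou26} recently proposed $V_P\geq d/12$ as the inequality missing from~\cite{HHK}, and checked it for $d\leq4$. He also suggested that $V_P-d/12$ might have a positive lower bound independent of $d$, with $1/20$ as a candidate. Theorem~\ref{thm:reflexive} confirms this, since $11/216>1/20$.

\begin{cor}\label{cor:real}
Let $P$ be a real reflexive polytope of dimension $d$. If $d\leq 6$ then the roots of $L_P$ satisfy~\eqref{eq:CS}. If $d\leq 8$ then $\vol(P)\geq2^d$.
\end{cor}

\subsection*{An outline of the proof}
Following Miyaoka~\cite{Miy87}, we bound $q(X)$ by the sum of the squares of Harder--Narasimhan slopes. We use the extension $\cE$ of $T_X$ by $\cO_X$ defined by $c_1(X)$, which was brought into this subject by Tian~\cite{Tia92}; see also~\cite{HI26}. The normalised slopes $\mu_1\geq\mu_2\geq\cdots$ of $\cE$ are positive and sum to $1$. The bound $\mu_1\leq1/2$ gives $b=4$, and we claim no novelty for that constant. To reach $b=3$ we show that $\mu_1+\mu_2\leq2/3$ apart from one configuration, which is treated separately.

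A term of the filtration defines a foliation, whose leaves are algebraic by Campana--P\u aun~\cite{CP19}. If the term meets $\cO_X$ trivially, it also defines a flat connection on $H$ along the leaves. Since $H$ is big, this connection has poles. The main point is that these poles lower the pseudo-effective threshold of a leaf by a definite amount.

\section{Slopes and foliations}\label{sec:slopes}
Throughout \S\S\ref{sec:slopes}--\ref{sec:proof}, $X$ is a Gorenstein terminal Fano variety of dimension $d\geq2$ and $H=-K_X$. ``General'' means very general, and ``snc'' means simple normal crossings. For Weil divisors $D,D'$ and a torsion-free sheaf $\cF$ we set
\[
\deg D:=\frac{D\cdot H^{d-1}}{H^d},\qquad
\langle D,D'\rangle:=\frac{D\cdot D'\cdot H^{d-2}}{H^d},\qquad
q(\cF):=\frac{(c_1^2-2c_2)(\cF)\cdot H^{d-2}}{H^d}.
\]
These numbers are computed on a general complete intersection surface, which is smooth. The function $q$ is additive in exact sequences. Write $D=(\deg D)H+D_0$. By the Hodge index theorem,
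\[
\langle D,D\rangle=(\deg D)^2-|D_0|^2,
\]
where $|\cdot|^2:=-\langle\cdot,\cdot\rangle$ is positive semi-definite on classes of degree zero.

The \emph{slopes} $\mu_1\geq\cdots\geq\mu_r$ of a sheaf $\cF$ of rank $r$ are the numbers $\deg/\operatorname{rank}$ of its Harder--Narasimhan quotients, each repeated according to its rank. Bogomolov's inequality, applied to each quotient, and the Hodge index theorem give
\begin{equation}\label{eq:bog}
q(\cF)\leq\mu_1^2+\cdots+\mu_r^2.
\end{equation}

A \emph{model} is a birational morphism $\nu\colon W\to X$ such that $W$ is smooth and projective and $\Exc(\nu)$ is a divisor. We write $H$ also for its pull-backs, and define $\deg$ on $W$ by the same formula. Exceptional divisors have degree zero, and pseudo-effective divisors have non-negative degree. We call a curve $C$ \emph{null} if $H\cdot C=0$. The hypotheses on $X$ enter through the fact that $H$ is Cartier, together with the following:
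\begin{equation}\label{eq:R}
K_W+H\sim R\geq0,\qquad \Supp R=\Exc(\nu),\qquad\text{every null curve lies in }\Supp R.
\end{equation}

\subsection{Two theorems of Campana--P\u aun}
\begin{thm}[\cite{CP19}]\label{thm:CP}
Let $V$ be a smooth projective variety.
\begin{enumerate}
\item\label{item:alg}
A foliation $\cG\subset T_V$ whose minimal slope with respect to some movable class is positive is algebraic, and the closures of its general leaves are rationally connected.
\item\label{item:pos}
Let $g\colon V\to Z$ be a fibration over a smooth projective variety, with general fibre $S$, and let $\cG=\ker dg$. Let $B$ be a $\Q$-divisor with snc support and coefficients in $[0,1]$, and let $M$ be a nef $\Q$-divisor. If $(K_V+B+M)|_S$ is pseudo-effective, then so is $K_\cG+B+M$.
\end{enumerate}
\end{thm}

\noindent
Part~\eqref{item:alg} is~\cite[Theorem~1.1]{CP19}. For part~\eqref{item:pos}, \cite[Theorem~3.4 and Remark~3.3]{CP19} state that if $K_V+B$ is pseudo-effective then so is $K_\cG+B^{\mathrm{hor}}$, where $B^{\mathrm{hor}}$ is the horizontal part of $B$; see also~\cite[Proposition~4.1]{Dru17}. To reduce to this, take $A$ ample on $V$ and $A'$ sufficiently ample on $Z$. Add to $B$ general representatives of $M+\varepsilon A$ and $g^*A'$ with small coefficients, and let $\varepsilon\to0$.

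An algebraic foliation $\cG\subset T_X$ is defined by a fibration $g\colon W\to Z$ on some model. We call a general fibre $S$ of $g$ the \emph{leaf}. In this setting part~\eqref{item:pos} gives
\begin{equation}\label{eq:pos}
K_S+(B+M)|_S\text{ pseudo-effective}\quad\Longrightarrow\quad\deg\cG\leq\deg B+\deg M.
\end{equation}

\subsection{The Atiyah sheaf}
Let $\cE$ be the sheaf of differential operators of order at most one on $\cO_X(H)$. It carries a Lie bracket and fits into an exact sequence
\[
0\longrightarrow\cO_X\longrightarrow\cE\longrightarrow T_X\longrightarrow0.
\]
Thus $\cE$ has rank $d+1$ and degree $1$, and $q(\cE)=q(X)$. A splitting of this sequence is a connection on $H$.

Let $\cF$ be a term of the Harder--Narasimhan filtration of $\cE$ or of $T_X$, and suppose that its slopes are positive. The bracket induces an $\cO_X$-linear map from $\bigwedge^2\cF$ to the quotient by $\cF$. The slopes of the source are at least $2\mu_{\min}(\cF)$, and those of the target are less than $\mu_{\min}(\cF)$. Hence the map vanishes, and $\cF$ is closed under the bracket.

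The first half of the next lemma is a form of Ou's generic ampleness theorem~\cite{Ou23}.

\begin{lemma}\label{lem:positive}
All slopes of $T_X$ and of $\cE$ are positive.
\end{lemma}

\begin{proof}
Let $\cG$ be the largest term of the filtration of $T_X$ with positive slopes, and suppose that $\cG\neq T_X$. Then $\deg\cG\geq1$, and $\cG$ is defined by a fibration $g\colon W\to Z$ with $\dim Z>0$. Write $H\sim_\Q g^*A+G$, where $A$ is an ample $\Q$-divisor and $G\geq0$. We may assume that $G$ has snc support. For small $s>0$, apply~\eqref{eq:pos} with $B=sG$ and $M=(1-s)H$. The hypothesis holds by~\eqref{eq:R}, so $\deg\cG\leq1-s\deg g^*A<1$. This is a contradiction.

Now let $\cQ\neq0$ be a torsion-free quotient of $\cE$ with $\deg\cQ\leq0$. Dividing $\cQ$ by the saturated image of $\cO_X$ gives a torsion-free quotient of $T_X$ of non-positive degree, which must be zero. Hence $\cO_X\to\cQ$ is an isomorphism in codimension one. This gives a holomorphic connection on the restriction of $H$ to a general complete intersection curve, which is impossible because $H$ is ample.
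\end{proof}

From now on $\mu_1\geq\cdots\geq\mu_{d+1}>0$ are the slopes of $\cE$. They sum to $1$.

\begin{lemma}\label{lem:connection}
Let $\cF\neq0$ be a term of the Harder--Narasimhan filtration of $\cE$, and let $\cG$ be the saturation of its image in $T_X$. Then $\cG$ is an algebraic foliation with rationally connected leaf $S$, and one of the following holds.
\begin{enumerate}
\item
$\cO_X\subset\cF$ and $\cG=\cF/\cO_X$. In particular $\deg\cF=\deg\cG$.
\item\label{item:poles}
$\cO_X\cap\cF=0$. Let $\Lambda$ be the divisor on $X$ cut out by the determinant of $\cF\to\cG$. Let $B$ be the reduced divisor supported on $\Exc(\nu)$ and the strict transform of $\Lambda$, on a model where this is snc. Then
\[
\deg\cF\leq\deg\cG-\deg B.
\]
The sheaf $\cF$ defines a flat meromorphic connection $\nabla$ on $H|_S$ with poles in $B$. Moreover $H|_S\equiv\Delta$ for a $\Q$-divisor $\Delta$ whose components are poles of $\nabla$ with non-zero residue.
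\end{enumerate}
\end{lemma}

\begin{proof}
The sheaf $\cG$ is closed under the bracket and has positive slopes, since both are true of $\cF$. So Theorem~\ref{thm:CP}\eqref{item:alg} applies on a model. The dichotomy holds because $\cF$ is saturated.

In case~\eqref{item:poles} we have $\deg\cF=\deg\cG-\deg\Lambda$. The inverse of $\cF\to\cG$ is a meromorphic splitting over $\cG$, holomorphic away from $\Lambda$. It respects brackets, so it defines a flat connection along $S$. The local connection forms are closed, and therefore have a constant residue $r_i$ along each component $B_i$ of $B|_S$. The residue theorem on general complete intersection curves in $S$ gives $H|_S\equiv-\sum r_iB_i$. Thus $H|_S$ lies in the complex span of those $B_i$ with $r_i\neq0$, and hence in their rational span.
\end{proof}

\section{Leaves of dimension one}\label{sec:dim1}
Let $\cC\subset T_X$ be a saturated subsheaf of rank one and positive degree. By Theorem~\ref{thm:CP}\eqref{item:alg} it is defined by a fibration $\pi\colon W\to Y$ with general fibre $C\cong\Proj^1$. By~\eqref{eq:R},
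\[
\ell:=H\cdot C=2+R\cdot C\geq2.
\]

We use the graph of the foliation along a curve, as in Bogomolov--McQuillan~\cite{BM16}. Let $T$ be the component of $W\times_YW$ that dominates $Y$. Let $p_1,p_2$ be its projections, and set $H_i:=p_i^*H$. Let $\Gamma$ be a general complete intersection of $d-1$ members of a very ample system $|mH|$. It lies in the locus where $X$ is smooth, $\nu$ is an isomorphism, $\cC$ is a subbundle, and the fibres of $p_1$ are curves.

The surface $p_1^{-1}(\Gamma)$ is irreducible, generically reduced and ruled over $\Gamma$, and it contains the diagonal section $\sigma$. Along $\sigma$ it has a smooth branch, consisting of the pairs $(\gamma,x)$ with $x$ in the local leaf through $\gamma$. The normal bundle of $\sigma$ in this branch is $\cC|_\Gamma$. Let $\Sigma\to\Gamma$ be the minimal resolution of the normalisation of $p_1^{-1}(\Gamma)$, let $f$ be a general fibre, and write $H$ for the pull-back of $H_2$. On $\Sigma$ we have
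\[
\sigma^2=c_1(\cC)\cdot\Gamma,\qquad H\cdot\sigma=H\cdot\Gamma,\qquad H\cdot f=\ell,\qquad H^2=m^{d-1}H_1^{d-1}H_2^2.
\]

For Picard number one the next bound is due to Liu--Liu~\cite{LL1}; compare also~\cite{Liu25,Liu26}.

\begin{prop}\label{prop:rank1}
We have $\deg\cC\leq1/\ell\leq1/2$.
\end{prop}

\begin{proof}
Set $a_j:=H_1^jH_2^{d+1-j}$. Then $a_1=a_d=\ell H^d$, so the Khovanskii--Teissier inequalities give $a_{d-1}\geq\ell H^d$. On $\Sigma$ this says that $H^2\geq\ell H\cdot\sigma$. Since $(H-\ell\sigma)\cdot f=0$, the Hodge index theorem gives $(H-\ell\sigma)^2\leq0$. Hence
\[
\ell^2\sigma^2\leq2\ell H\cdot\sigma-H^2\leq\ell H\cdot\sigma.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:section}
Suppose that the first term $\cL$ of the filtration of $\cE$ has rank one, and that $\mu_1>1/3$. Let $\cC$ be the saturation of its image in $T_X$, and let $\Lambda$ be the divisor of zeros of $\cL\to\cC$.
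\begin{enumerate}
\item\label{item:conic}
We have $\ell=2$. The curve $C$ is disjoint from $\Exc(\nu)$ and meets $\Supp\Lambda$ transversally in a single point. The component $D$ of $\Lambda$ through this point is therefore birational to $Y$.
\item\label{item:N}
Choose $Y$ so that the inverse map $j\colon Y\to D\subset X$ is a morphism, and set $N:=j^*H$. Then $N$ is a nef and big Cartier divisor, and
\[
0<\deg\pi^*N\leq1-2\mu_1.
\]
\item\label{item:orth}
We have $\langle c_1(\cL),\Lambda\rangle\leq0$.
\end{enumerate}
\end{prop}

\begin{proof}
The sheaf $\cL$ has rank one and positive degree, so it falls under Lemma~\ref{lem:connection}\eqref{item:poles}. Since $1/3<\deg\cC\leq1/\ell$ and $\ell$ is an integer, we have $\ell=2$ and $R\cdot C=0$. With $B$ as in that lemma, $H\cdot C\neq0$ forces $B\cdot C\geq1$. If $B\cdot C\geq2$, then~\eqref{eq:pos} with $M=0$ gives $\deg\cL\leq0$, which is false. This proves~\eqref{item:conic}.

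For~\eqref{item:N}, the divisor $N$ is nef and big because $H$ is ample and $j$ is birational onto its image. In particular $\deg\pi^*N>0$. Let $\sigma'$ be the section of $\Sigma\to\Gamma$ defined by $D$. Then $H\cdot\sigma'=\pi^*N\cdot\Gamma$ and $\sigma\cdot\sigma'\leq\Lambda\cdot\Gamma$, so
\[
c_1(\cL)\cdot\Gamma\leq\sigma^2-\sigma\cdot\sigma'.
\]
It is therefore enough to show that $(H-2\sigma)\cdot(\sigma-\sigma')\geq0$.

Write $\sigma-\sigma'\equiv\sum_yV_y$, where $V_y$ is a $\Q$-divisor supported on the fibre over $y\in\Gamma$. Adding multiples of fibres does not change the product with $H-2\sigma$. We may therefore replace each $V_y$ by an effective divisor that omits some component of its fibre. If $V_y\neq0$, some omitted component $\Theta$ meets $V_y$. Then $(\sigma-\sigma')\cdot\Theta>0$, so $\Theta$ is the unique component of this fibre that meets $\sigma$. Hence $\sigma\cdot V_y=0$ and $(H-2\sigma)\cdot V_y=H\cdot V_y\geq0$, as required.

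For~\eqref{item:orth}, let $C'$ be a general complete intersection curve in a component of $\Lambda$. The map $\cL\to T_X$ vanishes on $C'$, but $\cL\to\cE$ does not, because $\cL$ is saturated. We obtain a non-zero map $\cL|_{C'}\to\cO_{C'}$, so $c_1(\cL)\cdot C'\leq0$.
\end{proof}

\section{Leaves of dimension two}\label{sec:dim2}
In the next two results $S$ is an abstract surface and $H$ is a nef divisor on it with integer coefficients. As before, a curve is null if it has degree zero with respect to $H$.

\subsection{Conic bundles with a section}
\begin{lemma}\label{lem:conic}
Let $S\to\Proj^1$ be a smooth projective surface with general fibre $f\cong\Proj^1$ and a section $D$. Let $H$ be a nef divisor with $H\cdot f=2$ and $H\cdot D\geq1$. Suppose that $K_S+H\sim R\geq0$, and that every null curve lies in $\Supp R$. Let $\Delta\equiv H$ be a $\Q$-divisor whose horizontal part is $2D$. Then
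\[
h^0(S,K_S+\up{c\Delta})>0\qquad\text{for every rational }c\text{ with }2/3<c<1.
\]
\end{lemma}

\begin{proof}
Suppose that $\rho\colon S\to S'$ contracts a null $(-1)$-curve in a fibre. The hypotheses pass to $S'$, and $\Delta=\rho^*\Delta'$ with $\Delta':=\rho_*\Delta$. The support of $\Delta'$ is snc, so $K_S+\up{c\Delta}\geq\rho^*(K_{S'}+\up{c\Delta'})$. We may therefore assume that there are no such curves.

Now $K_S+H$ is non-negative on every component of a fibre, and zero on $f$. So it is zero on every component, and $R$ is a sum of $\varepsilon\geq0$ complete fibres. A non-reduced fibre contains a null curve, because $H\cdot f=2$ and $D$ meets a component of multiplicity one. Hence there are at most $\varepsilon$ non-reduced fibres.

Let $\rho\colon S\to S_0$ contract all components of fibres that do not meet $D$, so that $S_0$ is a $\Proj^1$-bundle. The anticanonical divisor is relatively nef on $S$, and hence on each intermediate surface. As $-K\cdot f=2$, every contracted $(-1)$-curve has multiplicity at most two in its fibre. For a component $\Theta$ of a fibre of $S$, write $m\in\{1,2\}$ for its multiplicity and $k\geq0$ for its coefficient in $K_{S/S_0}$. If $m=2$ then $k\geq2$.

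Write $\rho_*\Delta=2D+\sum_y\varphi_yf_y$, and set $\Phi:=\sum_y\varphi_y$ and $e:=D^2$. Since $K_S+H\equiv\varepsilon f$ is a pull-back from $S_0$, we have $\Delta=\rho^*\rho_*\Delta-K_{S/S_0}$. From $K_{S_0}\equiv-2D+(e-2)f$ we obtain
\begin{equation}\label{eq:ePhi}
e+\Phi=\varepsilon+2,\qquad 2e+\Phi=H\cdot D\geq1.
\end{equation}
Set $n_y:=\up{c\varphi_y}$ if the fibre of $S$ over $y$ is reduced, and $n_y:=\up{c\varphi_y-c+1/2}$ otherwise. Let
\[
G:=K_{S_0}+2D+\sum_yn_yf_y.
\]

We claim that $\rho^*G\leq K_S+\up{c\Delta}$. Along $D$ this holds because $\up{2c}=2$. Along a component $\Theta$ over $y$ it says that
\[
mn_y\leq\up{cm\varphi_y+(1-c)k}.
\]
This is clear when $m=1$. When $m=2$ it follows from $2n_y<2c\varphi_y+2(1-c)+1$ and $k\geq2$.

Finally, $G\sim(e-2+\sum n_y)f$. We have $e+c\Phi=(2c-1)(e+\Phi)+(1-c)(2e+\Phi)$, so~\eqref{eq:ePhi} gives
\[
e-2+\sum_yn_y\geq(2c-1)(\varepsilon+2)+(1-c)-2-\Big(c-\frac12\Big)\varepsilon\geq3c-3>-1.
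\]
The left-hand side is an integer, so $G$ has a non-zero section.
\end{proof}

\subsection{The threshold of a rational surface}
\begin{prop}\label{prop:surface}
Let $S$ be a smooth projective rational surface, let $H$ be a nef and big divisor, and let $B$ be a reduced snc divisor. Suppose that $K_S+H\sim R\geq0$, that every null curve lies in both $\Supp R$ and $B$, and that $H\equiv\Delta$ for a $\Q$-divisor $\Delta$ supported on $B$. Then $K_S+B+\frac23H$ is pseudo-effective.
\end{prop}

\begin{proof}
Contract null $(-1)$-curves until none is left, obtaining $\rho\colon S\to S_1$ with $H=\rho^*H_1$. The divisor $A_1:=K_{S_1}+H_1$ is linearly equivalent to $\rho_*R\geq0$. It is nef, since a curve on which it is negative would be a null $(-1)$-curve. Set $A:=\rho^*A_1$, so that $K_S+H-A$ is effective. There are three cases.

\smallskip
\noindent\emph{Case 1: $A^2>0$.}
Since $A\cdot\Delta>0$, some component $B_0$ of $B$ has $A\cdot B_0\geq1$. By Kawamata--Viehweg vanishing and Riemann--Roch on $B_0$,
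\[
\chi(K_S+2A+B_0)=h^0(K_S+2A)+g(B_0)-1+2A\cdot B_0\geq1.
\]
As $h^2$ vanishes, $K_S+2A+B_0$ is effective. The result follows from
\begin{equation}\label{eq:decomp}
3(K_S+B)+2H=(K_S+2A+B_0)+2(K_S+H-A)+(3B-B_0).
\end{equation}

\smallskip
\noindent\emph{Case 2: $A^2=0$ and $A\not\equiv0$.}
By the base-point-free theorem, $A$ defines a fibration $S\to\Proj^1$. A general fibre $f$ satisfies $K_S\cdot f=-H\cdot f<0$, so $f\cong\Proj^1$ and $H\cdot f=2$. The fibration has a section, so $A\equiv\varepsilon f$ for an integer $\varepsilon\geq1$. Let $B_0$ be the horizontal part of $B$, and set $m:=B_0\cdot f$. Then $m\geq1$, because $\Delta\cdot f=2$.

Suppose that $m\geq2$. The curve $B_0$ has at most $m$ connected components, so
\[
\chi(K_S+2f+B_0)=-1-\chi(\cO_{B_0})+2m\geq m-1\geq1.
\]
Thus $K_S+2f+B_0$ is effective, and we conclude using~\eqref{eq:decomp} with $f$ in place of $A$.

Suppose that $m=1$. Then $B_0$ is a section. It is not null, because $R\cdot f=0$ makes $R$ vertical. By Lemma~\ref{lem:conic}, $K_S+\up{c\Delta}$ is effective for $2/3<c<1$. Since $\up{c\Delta}\leq c\Delta+B$, the result follows on letting $c\to2/3$.

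\smallskip
\noindent\emph{Case 3: $A\equiv0$.}
Here $\rho_*R=0$, so $S_1$ contains no null curve. Thus $S_1$ is a del Pezzo surface and $H_1\equiv-K_{S_1}$. Set $B_1:=\rho_*B$, and let $t\leq1$ be the log canonical threshold of $B_1$. As $B$ contains every $\rho$-exceptional curve, $K_S+B\geq\rho^*(K_{S_1}+tB_1)$. So it is enough to show that $tB_1-\frac13H_1$ is pseudo-effective.

The nef cone of a del Pezzo surface is generated by fibres of conic bundles, which have $H_1$-degree $2$, and by pull-backs of lines under birational morphisms to $\Proj^2$, which have $H_1$-degree $3$. Indeed, an extremal nef class is semiample and defines a morphism to a variety of Picard number one. Let $C$ be such a generator and set $m:=B_1\cdot C$. Then $m\geq1$, because $H_1$ lies in the span of the components of $B_1$. We need $tm\geq H_1\cdot C/3$. We shall use that the log canonical threshold of a curve at a point is at least the reciprocal of its multiplicity there.

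Let $C$ be the fibre of a conic bundle. If $m=1$ then $B_1$ is snc and $t=1$. If $m\geq2$ then $B_1$ has multiplicity at most $m+1$ at a smooth point of a fibre, and at most $m/2+2\leq m+1$ at a node of a fibre. Hence $tm\geq m/(m+1)\geq2/3$.

Let $C$ be the pull-back of a line. The morphism $S_1\to\Proj^2$ blows up distinct points, and the image of $B_1$ is a curve of degree $m$. Away from the exceptional curves, $B_1$ has multiplicity at most $m$. Near an exceptional curve $E$ we have $B_1\leq E+B'$, where $E\not\subset B'$ and $B'\cdot E\leq m$. By inversion of adjunction, $(S_1,E+B'/m)$ is log canonical near $E$. Hence $tm\geq1$.
\end{proof}

\begin{cor}\label{cor:rank2}
Every term $\cF$ of rank two in the filtration of $\cE$ has $\deg\cF\leq2/3$.
\end{cor}

\begin{proof}
We use Lemma~\ref{lem:connection}. If $\cO_X\subset\cF$ then $\deg\cF\leq1/2$ by Proposition~\ref{prop:rank1}. Otherwise the leaf $S$ is a rational surface. By~\eqref{eq:R} and Lemma~\ref{lem:connection}\eqref{item:poles}, the restrictions of $H$, $R$ and $B$ to $S$ satisfy the hypotheses of Proposition~\ref{prop:surface}. Hence~\eqref{eq:pos} gives $\deg\cF\leq\deg\cG-\deg B\leq2/3$.
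\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
We must show that $q(\cE)\leq1/3$, with equality only for $\Proj^2$.

Suppose first that $\mu_1\leq1/3$. Then $q(\cE)\leq\mu_1\leq1/3$ by~\eqref{eq:bog}. All slopes are positive, so equality forces each of them to be $1/3$, and hence $d=2$. In that case $X$ is a smooth del Pezzo surface with $c_1^2=3c_2$ and $c_1^2+c_2=12$, so $X\cong\Proj^2$. Conversely, $\Proj^2$ gives equality.

From now on let $\mu_1>1/3$. We shall show that $q(\cE)<1/3$. The first term $\cL$ of the filtration has rank at most two, and Corollary~\ref{cor:rank2} excludes rank two. So Proposition~\ref{prop:section} applies, and we keep its notation. In particular $\mu_1<1/2$. By~\eqref{eq:bog},
\[
q(\cE)\leq\mu_1^2+\mu_2(1-\mu_1).
\]
It is therefore enough to prove that
\begin{equation}\label{eq:goal}
\mu_1+\mu_2\leq\frac23,
\end{equation}
since then $q(\cE)\leq\frac13-2(\mu_1-\frac13)(\frac12-\mu_1)<\frac13$.

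Let $\cF$ be the second term of the filtration, and let $k$ be the rank of $\cF/\cL$. If $k=1$ then~\eqref{eq:goal} is Corollary~\ref{cor:rank2}. If $k\geq3$ then $\mu_2\leq(1-\mu_1)/3$, and~\eqref{eq:goal} follows from $\mu_1<1/2$. So we assume that $k=2$.

The foliation $\cG$ attached to $\cF$ contains $\cC$, so its fibration factors through $Y$. We choose smooth models such that $W\to Y\to Z$ and $j$ are morphisms. By flattening, we may also arrange that no prime divisor of $X$ maps into a subset of codimension two in $Y$. Let $\cG_Y$ be the foliation defined by $Y\to Z$, and let $S_Y$ be its leaf. The leaf of $\cG$ is $S=\pi^{-1}(S_Y)$, and $N$ is nef and big on $S_Y$.

Set $\tau:=\deg(\cG/\cC)$. By our choice of $Y$, the differential of $\pi$ maps $\cG/\cC$ injectively into $\pi^*\cG_Y$ outside a subset of codimension two in $X$. The two sheaves have the same rank, so $\tau\leq-\deg\pi^*K_{\cG_Y}$. Applying Theorem~\ref{thm:CP}\eqref{item:pos} on $Y$, followed by Proposition~\ref{prop:section}\eqref{item:N}, we obtain
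\begin{equation}\label{eq:tau}
K_{S_Y}+2N|_{S_Y}\text{ pseudo-effective}\quad\Longrightarrow\quad\tau\leq2(1-2\mu_1).
\end{equation}

\subsection{Leaves of dimension three}
Suppose that $\cO_X\cap\cF=0$. Then $S$ is a threefold and $S_Y$ is a surface. The map $\cF/\cL\to\cG/\cC$ is generically an isomorphism, so $2\mu_2\leq\tau$. If~\eqref{eq:tau} applies then $\mu_1+\mu_2\leq1-\mu_1<2/3$, and we are done.

Otherwise, contract the $(-1)$-curves on $S_Y$ that are orthogonal to $N$ until none is left. On the resulting surface $K+2N$ is not nef. An extremal ray on which it is negative is spanned neither by a $(-1)$-curve nor by the fibre of a ruling, because $N$ is integral and positive on such curves. Hence there is a birational morphism $S_Y\to\Proj^2$ under which $\cO(1)$ pulls back to $N|_{S_Y}$.

Let $S'\subset S$ be the preimage of a general line. It is a smooth surface, ruled over $\Proj^1$, with general fibre $C$. Take $B$, $\nabla$ and $\Delta$ from Lemma~\ref{lem:connection}\eqref{item:poles}, applied to $\cF$. We check the hypotheses of Lemma~\ref{lem:conic} on $S'$.
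\begin{itemize}[leftmargin=2pc]
\item
We have $H\cdot C=2$. The divisor $D$ cuts out a section of $S'$, whose $H$-degree is the degree of $N$ on a line, namely $1$.
\item
By adjunction $K_{S'}+H\sim R|_{S'}+C$. This divisor is effective and contains every null curve.
\item
The restriction of $\nabla$ to $C$ is the connection defined by $\cL$, whose only pole is $D\cap C$. So $D$ is the only component of $\Delta$ that meets $C$, and its coefficient is $H\cdot C=2$.
\end{itemize}
Hence $K_{S'}+\up{c\Delta|_{S'}}$ has a non-zero section for $2/3<c<1$. Since $S'$ is general, rounding up commutes with restriction to $S'$. By Kawamata--Viehweg vanishing, $H^1(S,K_S+\up{c\Delta})=0$. The section therefore lifts to a section of $K_S+\up{c\Delta}+S'$.

It follows that $K_S+(B+\frac23H+\pi^*N)|_S$ is pseudo-effective. By~\eqref{eq:pos} and Proposition~\ref{prop:section}\eqref{item:N},
\[
\mu_1+2\mu_2=\deg\cF\leq\frac23+(1-2\mu_1).
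\]
Thus $\mu_1+\mu_2\leq\frac56-\frac12\mu_1<\frac23$, which proves~\eqref{eq:goal}.

\subsection{Remaining case}
Suppose that $\cO_X\subset\cF$. Here we do not prove~\eqref{eq:goal}, but improve~\eqref{eq:bog} instead. The leaf $S_Y$ is now a curve on which $N$ has positive degree, so~\eqref{eq:tau} applies.

Let $\cA\subset\cF$ be the preimage of $\cC$, and set $\lambda:=\deg\Lambda\geq0$. There is an exact sequence
\[
0\longrightarrow\cA/\cL\longrightarrow\cF/\cL\longrightarrow\cG/\cC\longrightarrow0
\]
whose outer terms are torsion-free of rank one, with $c_1(\cA/\cL)=\Lambda$. Hence $\lambda+\tau=2\mu_2<2/3$. Since $\cF/\cL$ is semistable, $\lambda\leq\tau$. We have two bounds for $q(\cF/\cL)$, the first from semistability and the second from the sequence:
\begin{align*}
q(\cF/\cL)&\leq2\mu_2^2,\\
q(\cF/\cL)&\leq\lambda^2-|\Lambda_0|^2+\tau^2=2\mu_2^2+\tfrac12(\tau-\lambda)^2-|\Lambda_0|^2.
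\end{align*}
Write $c_1(\cL)=\mu_1H+L_0$. Then $q(\cL)\leq\mu_1^2-|L_0|^2$. Proposition~\ref{prop:section}\eqref{item:orth} and the Cauchy--Schwarz inequality give $\mu_1\lambda\leq|L_0|\,|\Lambda_0|$.

Set $s:=3\lambda/2\in[0,1]$, and combine the two bounds with weights $1-s^2$ and $s^2$. Using $|L_0|^2+s^2|\Lambda_0|^2\geq2s\mu_1\lambda$, we find
\[
q(\cF)\leq\mu_1^2+2\mu_2^2+\tfrac12s^2(\tau-\lambda)^2-2s\mu_1\lambda\leq\mu_1^2+2\mu_2^2-\tfrac12\lambda^2.
\]
The last step uses $0\leq\tau-\lambda\leq2/3$ and $\mu_1>1/3$. By~\eqref{eq:bog}, $q(\cE/\cF)\leq\mu_2(1-\mu_1-2\mu_2)$. Write $\mu_1=1/3+y$ with $y>0$. Since $\mu_2\leq(1-\mu_1)/2$, we obtain
\begin{equation}\label{eq:last}
q(\cE)\leq\mu_1^2+\mu_2(1-\mu_1)-\tfrac12\lambda^2\leq\tfrac13+\tfrac32y^2-\tfrac12\lambda^2.
\end{equation}

We may assume that~\eqref{eq:goal} fails, that is, $\mu_2>1/3-y$. By~\eqref{eq:tau} we have $\tau\leq2/3-4y$, and so $\lambda=2\mu_2-\tau>2y$. Now~\eqref{eq:last} gives $q(\cE)<1/3$. This completes the proof of Theorem~\ref{thm:main}.\qed

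\subsection{Dimensions four and five}
\begin{cor}
Let $X$ be a Gorenstein terminal Fano variety of dimension $d$.
\begin{enumerate}
\item
If $d=4$ then $h^0(X,-K_X)>1+\frac7{36}(-K_X)^4$. If moreover $(-K_X)^4\geq124$, then the roots of $L_X$ satisfy~\eqref{eq:CS}.
\item
If $d=5$ then $h^0(X,-K_X)>3+\frac1{18}(-K_X)^5$.
\end{enumerate}
\end{cor}

\begin{proof}
Set $a:=c_1^d$ and $r:=c_1^{d-2}c_2/a$, so that $r>1/3$. By vanishing, $h^0(X,-K_X)=L_X(1)$. When $d=5$, Riemann--Roch gives $L_X(1)=3+a(1+r)/24$. When $d=4$ it gives
\[
L_X(z)=1+\frac a{24}(u^2+ru),\qquad u:=z(z+1).
\]
The bounds on $h^0$ follow. Condition~\eqref{eq:CS} is equivalent to $\operatorname{Re}u<-(\operatorname{Im}u)^2$. Real roots $u$ are negative, so they satisfy it. For non-real roots it becomes $r/2+r^2/4>24/a$, which holds when $a\geq124$.
\end{proof}

\section{Reflexive polytopes}\label{sec:reflexive}
\begin{proof}[Proof of Theorem~\ref{thm:reflexive}]
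Let $X$ be the toric Fano variety with anticanonical polytope $P$, and let $X'\to X$ be a projective crepant toric morphism with $X'$ simplicial and terminal. Let $D_i$ be the invariant prime divisors on $X'$, with primitive ray generators $u_i$. Set $a_i:=D_i\cdot H^{d-1}/H^d$, ordered so that $a_1\geq a_2\geq\cdots$. We have $c_1^2-2c_2=\sum D_i^2$, so the Hodge index theorem gives $q(X)\leq\sum a_i^2$.

The affine functions $y_i(x):=1+\langle u_i,x\rangle$ are non-negative on $P$ and integral at its vertices. Since $H\equiv\sum y_i(x)D_i$, we have
\[
\sum_ia_iy_i(x)=1\qquad\text{for all }x\in P.
\]
Taking $x=0$ gives $\sum a_i=1$. The origin is an interior point, so $y_1\geq2$ at some vertex. Hence $a_1\leq1/2$.

We claim that $a_2\leq1/3$. If $u_1+u_2\neq0$ then $y_1+y_2\geq3$ at some vertex, and the claim follows. Suppose that $u_1+u_2=0$. The corresponding faces $F_1,F_2$ of $P$ lie in parallel hyperplanes at lattice distance two. Let $v_i$ be the normalised $(d-1)$-dimensional volume of $F_i$, so that $a_i=v_i/(d!\vol(P))$. The Brunn--Minkowski inequality gives
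\[
d!\vol(P)\geq2\sum_{j=0}^{d-1}v_1^{j/(d-1)}v_2^{1-j/(d-1)}\geq2(v_1+v_2),
\]
so $a_2\leq1/4$.

Thus $(a_i)$ is majorised by $(1/2,1/3,1/6)$, and $q(X)\leq\frac14+\frac19+\frac1{36}=\frac7{18}$. This is~\eqref{eq:KM} with $b=36/11$. The other forms follow from Lemma~\ref{lem:moment} and the symmetry $\delta_j=\delta_{d-j}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:real}]
The case $d=1$ is trivial. Otherwise write the roots of $L_P$ as $-1/2\pm\sqrt{x_j}/2$, where $x_j\geq0$ for $1\leq j\leq\lfloor d/2\rfloor$, together with $-1/2$ when $d$ is odd. From $L_P(0)=1$, Lemma~\ref{lem:moment} and Theorem~\ref{thm:reflexive} we have
\[
\prod_j(1-x_j)=\frac{2^d}{\vol(P)},\qquad\sum_jx_j\leq\frac{7d(d-1)}{108}.
\]
The first equation shows that no $x_j$ equals $1$, and that the number of $x_j$ exceeding $1$ is even. If $d\leq6$ then $\sum x_j<2$, so none exceeds $1$. This is~\eqref{eq:CS}.

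If $d\leq8$ then $\sum x_j<4$, so either none or exactly two of the $x_j$ exceed $1$. If $x_1,x_2>1$ then $(x_1-1)(x_2-1)<1$, because $x_1+x_2<4$. In both cases the product is at most $1$.
\end{proof}

\section{Examples and a conjecture}\label{sec:examples}
\begin{example}
Let $X=\Proj(1,1,12,28,42)$, a Gorenstein canonical Fano fourfold. Its anticanonical polytope has normalised volume $3528$ and contains $680$ lattice points; see for instance~\cite{Dou26}. From $L_X(1)=1+(2c_1^4+c_1^2c_2)/12$ we find that $c_1^2c_2=1092$ on a crepant terminal model $X'$. Thus
\[
\frac{c_1^4}{c_1^2c_2}=\frac{42}{13}>3.
\]
So the bound on the roots in Theorem~\ref{thm:main} fails for $X$, and the inequality fails for the Gorenstein terminal weak Fano variety $X'$. The example also shows that the constant $36/11\approx3.27$ in Theorem~\ref{thm:reflexive} cannot be lowered below $42/13\approx3.23$.
\end{example}

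\begin{example}
Let $X=\Proj(1,1,1,1,6,9)$. Its singular charts have types $\frac16(1,1,1,1,3)$ and $\frac19(1,1,1,1,6)$, which are terminal by the Reid--Tai criterion. They are not Gorenstein. Writing $h$ for the class of $\cO(1)$, we have $c_1=19h$ and $c_2=120h^2$. Hence $c_1^5/(c_1^3c_2)=361/120>3$.
\end{example}

Theorem~\ref{thm:reflexive} suggests that a constant below $4$ holds for canonical singularities beyond the toric case. We have not proved this.

\begin{conjecture}
Every Gorenstein canonical Fano variety satisfies $q(X)\leq7/18$.
\end{conjecture}

\begin{thebibliography}{99}
\bibitem{Bat94}
V.~V. Batyrev, \emph{Dual polyhedra and mirror symmetry for Calabi--Yau hypersurfaces in toric varieties}, J. Algebraic Geom. \textbf{3} (1994), 493--535.
\bibitem{BGM22}
P.~Belmans, S.~Galkin and S.~Mukhopadhyay, \emph{Examples violating Golyshev's canonical strip hypotheses}, Exp. Math. \textbf{31} (2022).
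\bibitem{BM16}
F.~Bogomolov and M.~McQuillan, \emph{Rational curves on foliated varieties}, in: Foliation Theory in Algebraic Geometry, Springer, 2016, 21--51.
\bibitem{CP19}
F.~Campana and M.~P\u aun, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{129} (2019), 1--49; arXiv:1508.02456.
\bibitem{Dou26}
A.~Douai, \emph{On the lower bounds of the variance of a reflexive polytope}, arXiv:2611.41076.
\bibitem{Dru17}
S.~Druel, \emph{On foliations with nef anti-canonical bundle}, Trans. Amer. Math. Soc. \textbf{369} (2017); arXiv:1507.01348.
\bibitem{Gol09}
V.~V. Golyshev, \emph{On the canonical strip}, Russian Math. Surveys \textbf{64} (2009), 145--147.
\bibitem{HHK}
G.~Heged\"us, A.~Higashitani and A.~Kasprzyk, \emph{Ehrhart polynomial roots of reflexive polytopes}, Electron. J. Combin. \textbf{26} (2019); arXiv:1503.05739.
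\bibitem{HI26}
T.~Hisamoto and M.~Iwai, \emph{The Miyaoka--Yau inequality and the delta invariant for Fano varieties I, II}, arXiv:2607.25181 and arXiv:2610.38137.
\bibitem{IJL}
M.~Iwai, C.~Jiang and H.~Liu, \emph{Miyaoka type inequality for terminal threefolds with nef anti-canonical divisors}, arXiv:2303.00268.
\bibitem{Kaw92}
Y.~Kawamata, \emph{Boundedness of $\Q$-Fano threefolds}, Contemp. Math. \textbf{131}, Part 3 (1992), 439--445.
\bibitem{Liu25}
H.~Liu, \emph{A Kawamata--Miyaoka type inequality for Fano varieties of arbitrary Picard number}, arXiv:2511.13425.
\bibitem{Liu26}
H.~Liu, \emph{Kawamata--Miyaoka type inequality for varieties with nef anticanonical divisor}, arXiv:2608.26597.
\bibitem{LL1}
H.~Liu and J.~Liu, \emph{Kawamata--Miyaoka type inequality for $\Q$-Fano varieties with canonical singularities}, arXiv:2308.10440.
\bibitem{LL2}
H.~Liu and J.~Liu, \emph{Kawamata--Miyaoka-type inequality for $\Q$-Fano varieties with canonical singularities II: Terminal $\Q$-Fano threefolds}, \'Epijournal G\'eom. Alg\'ebrique \textbf{9} (2025), Article 12.
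\bibitem{Miy87}
Y.~Miyaoka, \emph{The Chern classes and Kodaira dimension of a minimal variety}, Adv. Stud. Pure Math. \textbf{10} (1987), 449--476.
\bibitem{Ou23}
W.~Ou, \emph{On generic nefness of tangent sheaves}, Math. Z. \textbf{304} (2023).
\bibitem{Tia92}
G.~Tian, \emph{On stability of the tangent bundles of Fano varieties}, Internat. J. Math. \textbf{3} (1992), 401--413.
\end{thebibliography}
\end{document}
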